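\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand\labelenumi{\rm(\roman{enumi})}

\newcommand{\calm}{\mathcal M}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\dN}{\mathsf N}
\newcommand{\dS}{\mathsf S}
\newcommand{\dNE}{\mathsf{NE}}
\newcommand{\dNW}{\mathsf{NW}}
\newcommand{\dSE}{\mathsf{SE}}
\newcommand{\dSW}{\mathsf{SW}}

\begin{document}

\title{Purely pseudo-Anosov surface groups and the signature problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
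We show that for every $g\ge 44$ the mapping class group of genus $g$ contains a closed surface group whose non-trivial elements are all pseudo-Anosov, and whose associated surface bundle has non-zero signature. Thus there are atoroidal surface bundles over surfaces with non-zero signature, and the second rational homology of the mapping class group is carried by a subgroup with no reducible elements. The proof constructs a surface in the figure-eight knot complement over which the Kent--Leininger family of tori acquires a new section. We end with some questions.
\end{abstract}

\subjclass[2020]{57K20, 57R22, 20F65}
\keywords{Mapping class group, pseudo-Anosov, surface bundle, signature, ping-pong}

\maketitle

\section{Introduction}\label{intro}

In 2024 Kent and Leininger \cite{KL} found the first closed surface groups in a mapping class group all of whose non-trivial elements are pseudo-Anosov. Such a group determines a surface bundle over a surface whose fundamental group contains no $\Z^2$. Their work, and that of Lafont, Miller and Ruffoni \cite{LMR}, left open the following question: can such a bundle have non-zero signature? We will show that it can.

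Let us fix the terminology. For an oriented surface $S$, possibly with marked points, let $\calm(S)$ be its mapping class group, and let $S_g$ be the closed surface of genus $g$. A mapping class is pseudo-Anosov if and only if no positive power of it fixes the isotopy class of an essential simple closed curve \cite{FM}. All surface bundles have oriented fiber and base. The signature of a closed oriented $4$-manifold $E$ is denoted by $\sigma(E)$.

\begin{definition}
A surface bundle $E\to B$ is \emph{purely pseudo-Anosov} if the monodromy of every non-trivial element of $\pi_1(B)$ is pseudo-Anosov. It is \emph{atoroidal} if $\pi_1(E)$ has no subgroup isomorphic to $\Z^2$.
\end{definition}

The monodromy of a purely pseudo-Anosov bundle is injective. If the fiber and the base are closed of genus at least two, such a bundle is atoroidal. Indeed a copy of $\Z^2$ would have infinite cyclic image in $\pi_1(B)$ and would meet the fiber group non-trivially, and a pseudo-Anosov map fixes no non-trivial conjugacy class.

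\begin{theorem}\label{main}
For every $g\ge 44$ there is a purely pseudo-Anosov $S_g$-bundle $E\to B$ over a closed surface of genus at least two with $\sigma(E)\ne0$. In particular $E$ is atoroidal.
\end{theorem}

Since $H_2(\calm(S_g);\Q)\cong\Q$ in this range \cite{Har}, and the signature of a bundle depends linearly on its class in this group, we get:

\begin{corollary}
For $g\ge44$, the group $H_2(\calm(S_g);\Q)$ is spanned by the fundamental class of a closed surface subgroup whose non-trivial elements are all pseudo-Anosov.
\end{corollary}

The theorem brings together the two subjects of Hamidi-Tehrani's paper \cite{HT}: subgroups with no unexpectedly reducible elements, and the lantern relation. The subgroups of the first kind that one gets from ping-pong with multi-twists, as in \cite{HT}, are free, so they carry no second homology. On the other side, Endo and Nagami \cite{EN} showed that the signature of a relation among Dehn twists is a weighted count of the lantern and chain relations needed to derive it. Bundles of non-zero signature go back to Atiyah \cite{A} and Kodaira \cite{Ko}, but their examples contain many essential tori. Theorem~\ref{main} says that a group can use these relations in an essential way and still have no reducible elements.

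The bundles of Kent and Leininger come from a family of tori with three marked points, parametrized by the figure-eight knot complement $M$. One restricts the family to a closed surface in $M$ and takes a fiberwise cover branched over the marked points. There are a great many suitable surfaces \cite{HRW}, but no choice of surface or cover gives non-zero signature, because the three sections have trivial normal bundles (see Lemma~\ref{covers}; compare \cite{LMR}). What is missing is a section with non-zero self-intersection. We construct one.

\begin{theorem}\label{section}
There is a purely pseudo-Anosov $S_4$-bundle $Y\to B$ over a closed surface of genus at least two, with $\sigma(Y)=0$, which has a section of non-zero self-intersection.
\end{theorem}

The idea is to color the base black and white. The new section follows one marked point over a black region and possibly another over a white region. It can pass from one marked point to the other in the cusp of $M$, where the points are close together, and also across a certain parallelogram, which serves as the meeting point of four squares of a checkerboard. Each such parallelogram contributes to the self-intersection. The main work is to fit these pieces into a closed surface with no parabolic elements.

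Section~\ref{basics} collects a ping-pong lemma and facts about branched covers and closed geodesic surfaces. Section~\ref{family} describes the family over $M$ and the cusp of $M$. In Section~\ref{bw} we build a surface with black and white boundary, and in Section~\ref{closing} we close it up. The section is constructed in Section~\ref{newsection}. The two theorems are proved in Section~\ref{application}, and Section~\ref{questions} contains some questions.

\begin{remark}
The family over $M$ and Theorem~\ref{KLthm} are due to Kent and Leininger. Producing signature by branching along a section is the method of Atiyah, Kodaira and Hirzebruch \cite{A,Ko,Hi}. Closed surfaces in cusped manifolds have been assembled from pieces, with the help of subgroup separability, by Masters and Zhang \cite{MZ} and by Baker and Cooper \cite{BC}. Sections~\ref{bw} and~\ref{closing} are in that spirit, though we do not use their results.
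\end{remark}

\section{Basics}\label{basics}

We use Klein's ping-pong argument in the following form. The reverse of an oriented edge $e$ is denoted by $\bar e$. The word \emph{loxodromic} includes pure translations.

\begin{lemma}[Tree ping-pong]\label{pp}
Let a group $G$ act on a tree without inversions, and on the sphere $S^2$ by M\"obius transformations. Suppose that closed topological discs $D(e)\subset S^2$ are assigned equivariantly to the oriented edges, so that
\begin{enumerate}
\item $D(\bar e)$ is the closure of the complement of $D(e)$;
\item $D(e)\cap D(e')=\emptyset$ if $e\ne e'$ have the same initial vertex.
\end{enumerate}
Then $D(e_{i+1})\subset\operatorname{int}D(e_i)$ along every reduced edge path, and every element of $G$ that fixes no vertex is loxodromic.
\end{lemma}

\begin{proof}
The disc $D(e_{i+1})$ misses $D(\bar e_i)$, which gives the inclusion. If $f\in G$ fixes no vertex, take an edge $e$ on its axis, oriented in the direction of translation. Then $f$ maps $D(e)$ into its interior and $f^{-1}$ maps $D(\bar e)$ into its interior. So $f$ has two fixed points, and it preserves no smooth area form on $S^2$. Hence it is neither parabolic nor elliptic.
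\end{proof}

For a bundle $E\to B$ of closed surfaces let $e(E)$ be the Euler class of the vertical tangent bundle. If $B$ is a closed surface then $3\sigma(E)=\langle e(E)^2,[E]\rangle$, and the value of $e(E)$ on a section is the self-intersection of that section.

\begin{lemma}\label{covers}
Let $E\to B$ be a bundle with closed fiber $S$ over a closed surface of positive genus, and let $Z_1,\dots,Z_m$ be disjoint sections. Let $S'\to S$ be a connected cover of degree $d$ branched only over the marked points $Z_i\cap S$, with local degrees $n_{ij}$ over the $i$-th point.
\begin{enumerate}
\item After $B$ is replaced by a finite cover, $S'\to S$ extends to a fiberwise branched cover $\pi\colon E'\to E$.
\item For any such extension,
\[
\sigma(E')=d\,\sigma(E)-\frac13\sum_{i}(Z_i\cdot Z_i)\sum_j\frac{n_{ij}^2-1}{n_{ij}}.
\]
\item If $E$ is purely pseudo-Anosov as a bundle of marked surfaces and all $n_{ij}\ge2$, then $E'$ is purely pseudo-Anosov as a bundle of closed surfaces.
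\end{enumerate}
\end{lemma}

\begin{proof}
These facts are standard. For (i), let $H$ be the subgroup of the fundamental group of the punctured fiber that defines $S'$, and let $H^+$ be its normalizer in $\pi_1(E\setminus\bigcup Z_i)$. Then $H^+$ has finite index, and $H^+/H$ is an extension of a closed surface group by a finite group. Such an extension splits over a subgroup of finite index: pass to the centralizer of the finite group, and kill the class of the resulting central extension in a finite cover. The preimage of a splitting defines $E'$.

Part (ii) is Hirzebruch's formula \cite{Hi}. It follows by squaring the Riemann--Hurwitz identity
\begin{equation}\label{RH}
e(E')=\pi^*e(E)-\sum_R (n_R-1)[R],
\end{equation}
where $R$ runs over the components of the ramification locus and $n_R$ is the local degree along $R$.

For (iii), a pseudo-Anosov homeomorphism of the marked surface lifts together with its foliations. One-pronged singularities occur only at marked points, and they lift to points with at least two prongs.
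\end{proof}

Let $k=\Q(\sqrt{-3})$, with ring of integers $\mathcal O_k$.

\begin{lemma}\label{planes}
Let $\G$ have finite index in $\mathrm{PSL}_2(\mathcal O_k)$, and let $c\in\G$ be a pure translation of $\Hh^3$. Among the planes that contain the axis of $c$, those whose stabilizer in $\G$ acts cocompactly on them are dense.
\end{lemma}

\begin{proof}
Planes correspond to indefinite Hermitian matrices $h$, up to real scalars. If $h$ has entries in $k$ and $-\det h$ is not a norm from $k$, then $h$ is anisotropic over $k$ and the stabilizer of its plane is cocompact \cite[Chapter 9]{MR}.

Represent $c$ by a matrix. Its trace $\tau$ is real, so it is an integer with $|\tau|>2$. The planes containing the axis correspond to the non-zero Hermitian solutions of $c^*hc=h$. These form a real vector space of dimension two, defined over $\Q$. Choose a non-zero solution $h$ with entries in $k$. Then $h'=\sqrt{-3}\,h(c-c^{-1})$ is a second one, and
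\[
\det(sh+th')=\det h\cdot\bigl(s^2+3(\tau^2-4)t^2\bigr).
\]
Since $\tau^2-4$ is not a square, some prime $p$ is inert in $k$ and split in $\Q(\sqrt{-3(\tau^2-4)})$. Over $\Q_p$ the form above is isotropic, so it has odd valuation on a non-empty open set. By weak approximation the rational pairs $(s,t)$ in this set are dense in $\R^2$. A number of odd valuation at $p$ is not a norm from $k$.
\end{proof}

\section{A family of tori over the figure-eight knot complement}\label{family}

The following notation is fixed for the rest of the paper.

\begin{itemize}
\item $\phi=(1+\sqrt5)/2$, and $\Lambda=\Z[\phi]$ is embedded as a lattice in $\R^2$ by $u\mapsto(u,\bar u)$, the bar denoting Galois conjugation. Elements of $\Lambda$ act on $\R^2$ and on $T=\R^2/\Lambda$ by multiplication.
\item $L=\operatorname{diag}(\phi^2,\phi^{-2})$ is multiplication by $\phi^2$.
\item $\bar M=(T\times\R)/(x,h)\sim(Lx,h-1)$. We call $h$ the \emph{height}, and $o=\{x=0\}$ the \emph{zero orbit}. Addition, and multiplication by elements of $\Lambda$, are defined fiberwise on $\bar M$.
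\item $M=\bar M\setminus o$ is the figure-eight knot complement, and $\G=\pi_1(M)$.
\end{itemize}

Near $o$ the vector $v=L^hx$ is well defined. So a tube around $o$ is a product $\{|v|<\epsilon\}\times S^1$, and multiplication by $\phi^2$ is given there by $v\mapsto Lv$. We have $H_2(M;\Z)=0$, and the hyperbolic structure identifies $\G$ with a subgroup of finite index in $\mathrm{PSL}_2(\mathcal O_k)$ \cite{MR}.

To a point $x\in M$ we associate the torus fiber of $\bar M$ through $x$, with the three marked points
\[
p_0=0,\qquad p_1=x,\qquad p_2=\phi^2x .
\]
They are distinct, since $1$, $\phi^2$ and $\phi^2-1=\phi$ are units. This gives a torus bundle $X\to M$ with three disjoint sections. Its vertical tangent bundle is trivial, because $L$ has positive eigenvalues.

\begin{theorem}[Kent--Leininger \cite{KL}]\label{KLthm}
The monodromy of every loxodromic element of $\G$ is a pseudo-Anosov mapping class of the torus with three marked points.
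\end{theorem}

\begin{proof}
We recall the argument, since our normalization matters later. Put $F=\pi_1(T\setminus0)\lhd\G$. Keep two of the marked points and translate one of them to $0$. This gives the family $(T;0,\varepsilon x)$ for a unit $\varepsilon$. Multiplication by $\varepsilon$ is a homeomorphism of $M$, and the monodromy of $f\in\G$ in the family $(T;0,x)$ acts on $F$ as conjugation by $f$.

Suppose the monodromy of a loxodromic $f$ fixes an essential curve $c$. If $c$ bounds a disc in $T$, keep two marked points in that disc. Then $\varepsilon_*(f)$ centralizes a peripheral element of $F$, which is impossible. Otherwise $c$ has a rational slope. No non-zero power of $L$ fixes it, so $f\in F$. The fundamental group of the complement of a curve in $T\setminus 0$ is its own normalizer in $F$. Taking $\varepsilon=1$ and $\varepsilon=\phi^2$, we see that $f$ can be homotoped off $c$ and off $L^{-1}c$ in $T\setminus0$. These two curves fill, so $f$ is trivial or peripheral, again a contradiction. The same applies to the powers of $f$.
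\end{proof}

We need the standard ideal triangulation of $M$ \cite{T,Gu}. Its edges are the segments between lattice points with vector $\pm\phi^k$. Its tetrahedra are the parallelograms with sides $\phi^k,\phi^{k+1}$, each taken with both diagonals. In $M$ there are two edges, the \emph{even} and the \emph{odd} one according to the parity of $k$. The two tetrahedra are regular.

Let $C=\{0<|v|<\delta\}\times S^1$ be a cusp neighborhood and $\widetilde C$ its universal cover. An end of an edge in $\widetilde C$ is labelled by a pair $(q,k)$ with $q\equiv k \pmod 2$. Here $\pm\phi^k$ is its outgoing vector, and the argument of this vector, lifted to $\R$, lies between $q\pi/2$ and $(q+1)\pi/2$. For example
\[
1\leftrightarrow(0,0),\qquad \phi\leftrightarrow(-1,1),\qquad -\phi\leftrightarrow(1,1),\qquad -1\leftrightarrow(2,0).
\]
The deck group of $\widetilde C$ is generated by translation by $(4,0)$ and translation by $(0,2)$. The latter changes the height and fixes $v$. The symmetry $x\mapsto-x$ acts as translation by $(2,0)$, and multiplication by $\phi$ acts as $(q,k)\mapsto(-1-q,k+1)$.

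Each corner of a tetrahedron involves three consecutive exponents, the outer two in one quadrant and the middle one in an adjacent quadrant. So if the cusp is put at $\infty$ in the upper half-space, the edge $(q,k)$ is the vertical line over $(\sqrt3\,q+ik)/2$. We use $(q,k)$ as coordinates on the boundary plane, and measure distances there in the Euclidean metric. The six unit vectors of the lattice are
\[
\dN=(0,2),\quad \dNE=(1,1),\quad \dSE=(1,-1),
\]
and their negatives $\dS,\dSW,\dNW$.

Consider a hyperbolic half-plane that is bounded by an edge and contains one of the six faces around that edge. Its boundary at infinity is a closed circular arc. When either end of the edge is put at $\infty$, this arc becomes a ray in one of the six directions.

\begin{lemma}\label{ends}
The directions of the ray at the two ends of the edge correspond as follows:
\[
\begin{array}{llll}
\text{even edge:}&\dN\leftrightarrow\dNE,&\dSE\leftrightarrow\dNW,&\dS\leftrightarrow\dSW;\\
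\text{odd edge:}&\dN\leftrightarrow\dNW,&\dNE\leftrightarrow\dSW,&\dS\leftrightarrow\dSE.
\end{array}
\]
\end{lemma}

\begin{proof}
Take the edge from $0$ to $1$, with ends $(0,0)$ and $(2,0)$. Three of its faces have third vertex $u=\phi^2,\phi,\phi^{-1}$. Seen from $0$ these vertices are $(0,2)$, $(-1,1)$, $(-1,-1)$, in the directions $\dN,\dNW,\dSW$. Seen from $1$ they are $u-1=\phi,\phi^{-1},-\phi^{-2}$, that is $(3,1)$, $(3,-1)$, $(2,-2)$, in the directions $\dNE,\dSE,\dS$. The symmetry $x\mapsto1-x$ exchanges the ends and gives the other three faces. Multiplication by $\phi$ gives the second line.
\end{proof}

\section{A surface with black and white boundary}\label{bw}

We will glue a compact surface $P$ from two kinds of pieces, \emph{joints} and \emph{hubs}. Hubs lie in the cusp, and joints run from the cusp to the cusp.

\subsection*{Joints} A joint is an ideal polygon whose sides are edges of the triangulation. Each side is colored and is provided with a half-plane. There are two kinds.

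The \emph{square} is the parallelogram $\{s+t\phi: 0\le s,t\le1\}$ in the fiber at height $0$. It spans the equator of a tetrahedron. The sides parallel to $1$ are black and those parallel to $\phi$ are white. Its corners and the rays of its half-planes are as follows:
\[
\begin{array}{lll}
\text{vertex }0: &\text{black end }(0,0),\ \text{ray }\dSE; &\text{white end }(-1,1),\ \text{ray }\dSW;\\
\text{vertex }1: &\text{black end }(2,0),\ \text{ray }\dNW; &\text{white end }(3,1),\ \text{ray }\dNE.
\end{array}
\]
The corners at $\phi^2$ and $\phi$ are obtained from these two by translation by $(2,0)$. Lemma~\ref{ends} shows that the rays at the two ends of each side belong to the same half-plane.

The black ray at $0$ points directly away from the white end, and the white ray at $1$ points directly away from the black end. So the four half-planes prolong the four different faces of the tetrahedron across the four sides. The circles of two faces meet only in two vertices. Therefore the four arcs at infinity meet only at vertices, and each contains no vertex other than its endpoints.

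A \emph{bigon} is an edge together with two different half-planes as in Lemma~\ref{ends}. Both of its sides are black if the edge is even, and both are white if it is odd. Its two arcs also meet only at its vertices.

\subsection*{Hubs} A \emph{black arc} is an embedded polygonal arc in the $(q,k)$-plane with the following properties. Its vertices have even coordinates, its sides have directions $\dSE,\dN,\dSW$, and its first and last sides have direction $\dSE$. For a \emph{white arc} the vertices have odd coordinates, the directions are $\dNE,\dS,\dNW$, and the first and last are $\dNE$.

An interior vertex where the direction changes from $d$ to $d'$ is a \emph{bend} of type $(d,d')$. Let $d\mapsto\hat d$ be the involution that fixes $\dSE$ and $\dNE$, exchanges $\dN$ with $\dSW$, and exchanges $\dS$ with $\dNW$. The \emph{dual} of the type $(d,d')$ is $(\hat d',\hat d)$. An arc is \emph{balanced} if each type of bend occurs in it as often as its dual.

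The reason for this definition is the following. The two sides at a bend of type $(d,d')$ lie on rays with directions $-d$ and $d'$, and these determine a bigon. By Lemma~\ref{ends}, the rays at the other end of this bigon are $\hat d$ and $-\hat d'$. These are the rays of a bend of the dual type, with the incoming and outgoing sides interchanged.

\begin{lemma}\label{hub}
For every $r>0$ there are integers $a_1,a_2,b_1,b_2$ and four pairwise disjoint balanced arcs, namely, for $i$ modulo $2$,
\begin{itemize}
\item a black arc from $(0,2a_i)$ to $(2,2b_i)$,
\item a white arc from $(3,2b_i+1)$ to $(-1,2a_{i+1}+1)$,
\end{itemize}
with the following property. Call the bends and the four pairs
\[
A_i=\{(-1,2a_i+1),(0,2a_i)\},\qquad B_i=\{(2,2b_i),(3,2b_i+1)\}
\]
\emph{corners}. Then each corner is at distance more than $r$ from the other corners and from the sides that are not incident to it.
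\end{lemma}

\begin{proof}
First ignore the lattice. Choose four points $A_1,B_1,A_2,B_2$ on the vertical axis and a simple closed curve that visits them in this order. We require that it arrive at $A_i$ along a segment of direction $\dNE$ and leave along one of direction $\dSE$, and that it arrive at $B_i$ in direction $\dSE$ and leave in direction $\dNE$. Enclose its four open subarcs in disjoint connected open sets that miss the four points.

Each of our two triples of directions spans the plane positively. So, keeping short initial and final segments, we can replace each subarc by a polygonal path in its open set that uses only the permitted directions. Deleting loops makes these paths embedded.

Consider a path from $A_i$ to $B_i$. Its endpoints are on a vertical line and it has a side of direction $\dSE$, so it also has one of direction $\dSW$. Hence any small displacement can be compensated by changing the lengths of two sides. We may therefore interrupt a side of direction $\dSE$ by a very short side of direction $\dN$ or $\dSW$, keeping the endpoints fixed and the closed curve simple.

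The first operation adds a bend of type $(\dSE,\dN)$ and the second adds one of type $(\dSW,\dSE)$. Neither changes the other count, so we can make these two numbers equal and positive. The path begins and ends in direction $\dSE$, so it enters this direction as often as it leaves it. Hence the types $(\dN,\dSE)$ and $(\dSE,\dSW)$ also occur equally often. The two remaining types are self-dual, so the path is balanced. The other two paths are treated in the same way.

Now dilate by a large factor, and choose $a_i,b_i$ so that the prescribed endpoints are within bounded distance of the dilated points. Round the sides of a black path to multiples of $2\dSE$, $2\dSW$ and $\dN$. The error in its endpoint is a bounded vector with even coordinates. It can be corrected using one side of direction $\dSE$ and one of direction $\dN$. Do likewise for the white paths. All lengths change by bounded amounts, and at $A_i$ and $B_i$ the two incident sides lie on disjoint rays. So the lemma holds if the factor is large enough.
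\end{proof}

We call the resulting cyclic sequence of corners and sides the \emph{hub} $K$. Let $K'$ be its translate by $(2,0)$. The corners $A_i$ and $B_i$ of $K$ are lifts to $\widetilde C$ of the corners of the square at $0$ and at $1$. The corresponding corners of $K'$ are lifts of those at $\phi^2$ and $\phi$. Note that
\begin{equation}\label{vertical}
\text{$A_1$ and $A_2$ differ only in height, and so do $B_1$ and $B_2$.}
\end{equation}

\subsection*{The surface $P$} Take two discs, one for each hub, and two copies of the square with its corners cut off. Glue the $i$-th square to the corners $A_i,B_i$ of both hubs.

Since the arcs are balanced, there is a bijection $\kappa\mapsto\kappa^*$ of the set of bends of $K$ that takes each bend to one of dual type. Every bend has one copy in $K$ and one in $K'$, and these lie over the two different ends of the same edge of $M$. Choose an orientation of each of the two edges of $M$. For every $\kappa$, join the copy of $\kappa$ over the initial end to the copy of $\kappa^*$ over the terminal end by a bigon, thought of as a thin rectangle. Match the sides according to their rays.

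The result is a compact surface $P$. It has a map $x\colon P\to M$ that is the obvious one on the joints. On a hub it is the projection of a map to the contractible space $\widetilde C$ that takes the corners to their prescribed positions.

Each boundary component of $P$ is entirely black or entirely white. Orient the hubs by their cyclic order. A bigon joins incoming sides to outgoing sides. The hubs cross every corner of every square in the direction of increasing $q$. Hence $P$ is oriented, and \emph{the two squares have the same orientation} as subsets of the fiber.

For a circular arc $\alpha$ and $\eta>0$, the \emph{$\eta$-lens} around $\alpha$ is the union of the closed circular arcs that have the same endpoints and make an angle at most $\eta$ with $\alpha$.

\begin{prop}\label{Pprop}
If $r$ is large enough, the following hold.
\begin{enumerate}
\item Every non-trivial element of $\pi_1(P)$ maps to a loxodromic element of $\G$.
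\item To the boundary lines $\ell$ of the universal cover $\widetilde P$ one can assign, equivariantly, circular arcs $\alpha_\ell$ that join the two fixed points of the stabilizer of $\ell$. In particular this stabilizer consists of pure translations.
\item For some $\eta>0$ the $\eta$-lenses $U_\ell$ around the arcs $\alpha_\ell$ are pairwise disjoint.
\end{enumerate}
\end{prop}

\begin{proof}
The group $\pi_1(P)$ acts freely on the tree whose vertices are the joints and hubs of $\widetilde P$ and whose edges are the corners. Develop $\widetilde P$ into $\Hh^3$. Every side of a piece then has an \emph{arc} in $S^2$. For a joint this is the boundary of its half-plane, and for a hub it is the Euclidean segment itself.

Let $e$ be a corner, oriented from the hub to the joint, and put its cusp at $\infty$. Let $D(e)$ be the closed Euclidean disc of radius $r_0$ about the corner (about its black point, if it has two), and let $D(\bar e)$ be the closure of the complement. There are finitely many joints up to isometry, independently of $r$. As $r_0\to\infty$ the discs $D(\bar e)$ shrink to the vertices of the joint. So we can choose first $r_0$, and then $r>2r_0+2$, so that at every vertex of the tree:
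\begin{itemize}
\item[(a)] the discs of the outgoing edges are pairwise disjoint;
\item[(b)] the arc of a side misses the discs of those outgoing edges that are not incident to the side.
\end{itemize}
Now (i) follows from Lemma~\ref{pp}.

For (ii), let $c$ generate the stabilizer of $\ell$. Let $J_j$, $j\in\Z$, be the successive joints along $\ell$, and let $\alpha_j$ be the arc of the side of $J_j$ that $\ell$ follows. Put the common vertex of $J_j$ and $J_{j+1}$ at $\infty$. Then $\alpha_j$ and $\alpha_{j+1}$ are oppositely directed rays on one line, which overlap in the side of the hub between them. Hence all the $\alpha_j$ lie on one circle $\Sigma$, which is invariant under $c$ and so contains the fixed points of $c$.

Let $\beta_j$ be the closure of $\Sigma\setminus\alpha_j$. In the same picture $\beta_{j+1}$ is a ray that starts at the corner of $J_{j+1}$ and points away from the corner of $J_j$. So it lies in the disc of the edge that leaves $J_j$ forwards along $\ell$. By nesting, this disc contains all $\beta_i$ with $i>j$. In the same way all $\beta_i$ with $i<j$ lie in the disc of the edge that leaves $J_j$ backwards. These two discs are disjoint, so no $\beta_i$ contains a fixed point of $c$.

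The union of the $\beta_i$ is connected and $c$-invariant. It is therefore one of the two open arcs into which the fixed points of $c$ divide $\Sigma$. Let $\alpha_\ell$ be the complementary closed arc. This proves (ii). Note that $\alpha_\ell$ is contained in the arc of every side that $\ell$ follows, and contains no vertex of any $J_j$.

For (iii), suppose that $\ell\ne\ell'$ pass through a common vertex of the tree. Either they follow different sides of a joint, or they follow non-adjacent sides of a hub. In both cases $\alpha_\ell\cap\alpha_{\ell'}=\emptyset$. Also, by (b), $\alpha_\ell$ misses $D(e)$ whenever $e$ starts on $\ell$ and is not an edge of $\ell$. Each of these two statements concerns finitely many orbits of pairs of compact sets, so both remain true for $\eta$-lenses when $\eta$ is small.

Finally suppose that $\ell$ and $\ell'$ have no common vertex, and let $e_1,\dots,e_m$ be the shortest path from $\ell$ to $\ell'$. Then $U_{\ell'}$ misses $D(\bar e_m)$, so it lies in $D(e_m)\subset D(e_1)$, which $U_\ell$ misses.
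\end{proof}

\section{Closing up the surface}\label{closing}

Fix $P$ and $\eta$ as in Proposition~\ref{Pprop}. For each boundary component of $P$ choose a lift $\ell$, and let $c\in\G$ be the corresponding oriented generator of its stabilizer. By Lemma~\ref{planes} there are two different planes $\Pi_1,\Pi_2$ through the axis of $c$, with cocompact stabilizers, such that $\Pi_i$ contains a half-plane $H_i$ whose arc at infinity makes an angle less than $\eta/2$ with $\alpha_\ell$. Write $-H_i$ for the other half of $\Pi_i$.

Let $\rho$ be a large number, to be chosen below. Cyclic subgroups of surface groups are separable \cite{Sc}. So there is a closed oriented surface $Q_i$, the quotient of $\Pi_i$ by a subgroup of $\G$ containing $c$, in which $c$ is a simple closed geodesic with an embedded collar of width $\rho$ on each side.

Cut $Q_i$ along $c$. This creates a boundary component $\partial_i^+$ on the side of $H_i$ and a boundary component $\partial_i^-$ on the side of $-H_i$. Glue $\partial_1^-$ to $\partial_2^-$. We call the result the \emph{connector} of this boundary component of $P$. It may be disconnected, but each of its components has positive genus. It can be oriented so that its two boundary components are $c$ and $c^{-1}$.

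Now take four copies $P_{ab}$ of $P$, for $a,b\in\{0,1\}$, and give $P_{ab}$ the orientation of $P$ multiplied by $(-1)^{a+b}$. Attach connectors as follows.
\begin{itemize}
\item For each black boundary component and each $a$, join its copies in $P_{a0}$ and $P_{a1}$ by a connector. This connector has \emph{type} $a$.
\item For each white boundary component and each $b$, join its copies in $P_{0b}$ and $P_{1b}$ by a connector. This connector has \emph{type} $b$.
\end{itemize}
We obtain a closed oriented surface $B_0$, possibly disconnected, and a map $x\colon B_0\to M$. At the two ends of a connector we use the same homotopy between the boundary of $P$ and the geodesic $c$.

\begin{prop}\label{closed}
If $\rho$ is large enough, then for each component of $B_0$ every non-trivial element of the fundamental group maps to a loxodromic element of $\G$.
\end{prop}

\begin{proof}
Cut the component into copies of $P$ and components of the cut surfaces $Q_i$, and consider the Bass--Serre tree of this decomposition. The non-trivial elements of the vertex groups are loxodromic. For the other elements we apply Lemma~\ref{pp}.

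To an edge from a copy of $\widetilde P$ across a boundary line $\ell$ assign the lens $U_\ell$, and to its reverse the closure of the complement. For an edge between a piece of $Q_1$ and a piece of $Q_2$, choose a circle through the fixed points of $c$ that separates the arc of $-H_1$ from that of $-H_2$. Assign to each orientation of the edge the side of this circle containing the arc of the piece at which the edge ends. Extend these choices equivariantly.

At a vertex of type $\widetilde P$ the outgoing discs are disjoint by Proposition~\ref{Pprop}. Consider a vertex that develops to a convex subset $\widetilde Q$ of a plane $\Pi$. A boundary geodesic of $\widetilde Q$ divides $\Pi$ into an inner half-plane, which contains $\widetilde Q$, and an outer one. The corresponding outgoing disc is a union of circular arcs with the same endpoints as this geodesic. They all make an angle at least $\theta$ with the arc of the inner half-plane, for some $\theta\in(0,\pi/2)$ that is independent of $\rho$.

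It follows that nearest point projection to $\Pi$ takes this disc into the closure, in $\Pi\cup\partial\Pi$, of the $r_1$-neighborhood of the outer half-plane, where $\sinh r_1=\cot\theta$. Different outer half-planes are at distance at least $2\rho$. So the outgoing discs are disjoint if $\rho>r_1$.
\end{proof}

\section{A section that changes from one marked point to another}\label{newsection}

Pull the bundle $X$ back to $B_0$. A section is then a map $z\colon B_0\to\bar M$ with the same height as $x$. Put $Z=p_0\cup p_1\cup p_2$, and recall that $p_a=ax$ for $a=0,1$.

\begin{definition}
A section is \emph{even} if it meets $Z$ in finitely many points, and its local intersection number at each of them is even.
\end{definition}

\begin{prop}\label{even}
There is a connected finite cover $B$ of a component of $B_0$ over which $X$ has an even section $z$ with $z\cdot Z\ne0$.
\end{prop}

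The section will stay close to $p_a$ over the connectors of type $a$. We begin with the squares. On the square $x=s+t\phi$ of $P_{ab}$ put
\[
z_{00}=0,\qquad z_{11}=x,\qquad z_{10}=s,\qquad z_{01}=t\phi+\beta,
\]
where $\beta=st(1-s)(1-t)$. Modulo $\Lambda$ we have $z_{ab}=ax$ on the black sides and $z_{ab}=bx$ on the white sides.

\begin{lemma}\label{sq}
Let $a\ne b$. Over the open square, $z_{ab}$ misses $Z$. Near a vertex, where $x$ and $z_{ab}$ are represented by small vectors, $z_{ab}$ also misses the ray $\{-\tau x:\tau\ge0\}$.
\end{lemma}

\begin{proof}
The differences between $z_{ab}$ and the three marked points are, up to sign,
\[
s,\quad t\phi,\quad s\phi+t\phi^3\quad\text{for }z_{10};
\qquad
t\phi+\beta,\quad s-\beta,\quad (s+t)\phi^2-\beta\quad\text{for }z_{01}.
\]
Each of $(1,\phi)$, $(\phi,\phi^3)$ and $(1,\phi^2)$ is a basis of $\Lambda$, and $0<\beta<s<1$. So none of these is in $\Lambda$.

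Near a vertex write $x=s'+t'\phi$ with $s',t'$ small and non-zero. Then $z_{10}=s'$ and $z_{01}=t'\phi+\beta$. Compare coefficients of $\phi$ in the equation $z_{ab}=-\tau x$. In the first case we get $\tau=0$, and hence $s'=0$. In the second we get $\tau=-1$.
\end{proof}

Fix $\epsilon$ so that the tube $\{|v|<2\epsilon\}\times S^1$ is embedded in $\bar M$. We take the cusp neighborhood $C$ and the corners cut off the squares so small that, over them, $p_1$, $p_2$ and the $z_{ab}$ lie in the $\epsilon$-tube. Let $N_0,N_1$ be thin tubular neighborhoods of the sections $p_0,p_1$.

\begin{lemma}\label{overP}
Each $P_{ab}$ has an even section that lies in $N_a\setminus p_a$ over the black boundary and in $N_b\setminus p_b$ over the white boundary. It lies in the $\epsilon$-tube over the hubs. On the squares it is a small perturbation of $z_{ab}$.
\end{lemma}

\begin{proof}
If $a=b$, push $p_a$ off itself along a non-vanishing vertical vector field. So let $a\ne b$. On the squares use $z_{ab}$, pushed slightly off $Z$ along the sides by restricting it to a slightly smaller square. This defines the section over the four corners $A_1,B_1,A_2,B_2$ of each hub. Over the four arcs between them, we must choose it alternately in $N_0\setminus p_0$ and in $N_1\setminus p_1$.

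For $0<|v|<\delta$ let
\[
W_v=\{w\in\R^2:|w|<\epsilon\}\setminus\bigl(\{-\tau v:\tau\ge0\}\cup\{v,Lv\}\bigr).
\]
The ray does not contain $Lv$, since $L$ has positive eigenvalues. So $W_v$ is a slit disc from which the points $p_1$ and $p_2$ have been removed. These sets form a bundle $W$ over the universal cover $\widetilde D$ of the punctured disc $\{0<|v|<\delta\}$. As $\widetilde D$ is contractible, $\pi_1(W)$ is free on a meridian of $p_1$ and a meridian of $p_2$. Its quotient by the squares of the meridians is the infinite dihedral group $\Z/2*\Z/2$.

By Lemma~\ref{sq}, the section over the corners lies in $W$. Project the boundary of the hub from $\widetilde C$ to $\widetilde D$ by forgetting the height. By \eqref{vertical}, the corners $A_1$ and $A_2$ have the same image, and the sections over them agree. The same holds for $B_1$ and $B_2$. Therefore the two black arcs project to paths that are homotopic with fixed endpoints, and so do the two white arcs.

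Over the two arcs of type $0$ choose the section in $N_0\cap W$, whose fibers are contractible. Over one arc of type $1$ choose any section in $N_1\setminus p_1$ with the given end values. Over the other choose the corresponding homotopic one. The section over the whole boundary of the hub is then freely homotopic in $W$ to $f^2$, where $f$ is the loop given by half of the boundary.

We are free to add one turn around $p_1$ over both arcs of type $1$. This changes the parity of the length of $f$ as a word in the meridians, so we may assume that this length is odd. An element of odd length in the infinite dihedral group is an involution. So $f^2$ is a product of conjugates of squares of meridians and their inverses. This means that the section extends over the hub, inside the slit discs, as an even section.

Finally, a bigon is attached along two opposite ends, over which the section lies in $N_a\setminus p_a$ or in $N_b\setminus p_b$, according to the color. Extend it across the bigon within the same set.
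\end{proof}

Over a connector of type $a$, extend the section inside $N_a$ so that it meets $p_a$ in at most one point on each component. This defines a section $z$ over $B_0$. It need not yet be even, but we can compute its intersection numbers.

\begin{lemma}\label{count}
We have $z\cdot p_0=z\cdot p_1=z\cdot p_2=\pm2$.
\end{lemma}

\begin{proof}
Write $p_i=\gamma x$ with $\gamma\in\{0,1,\phi^2\}$. Then $z\cdot p_i$ is the intersection number of the map $z-\gamma x\colon B_0\to\bar M$ with the zero orbit. We compute the homology class of this map.

Undo the small perturbations, so that $z=z_{ab}$ on the squares. We may also assume that $z$ is exactly $p_0$ or $p_1$, according to the type, on the connectors, on the bigons and on the black and white arcs of the hubs. We split the resulting $2$-cycle into four cycles.

\emph{Connectors.} The two boundary curves of a connector map to the same loop with opposite orientations. So the connector is a cycle in $M$. On a connector of type $a$ our map is $x$ followed by multiplication by $a-\gamma$. Since $H_2(M)=0$, it contributes nothing.

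\emph{Bigons.} A black bigon has the same image in $P_{a0}$ and $P_{a1}$, with opposite orientations. So the black bigons cancel in pairs, and likewise the white ones.

\emph{Hubs.} Take the sum of all the hubs and subtract all the corners that were cut off the squares. The black and white parts of the boundary cancel in pairs, as before. So this is a cycle in the $2\epsilon$-tube, which is a solid torus. It contributes nothing.

\emph{Squares.} What remains is the sum of the full squares, which is a cycle in the fiber $T$. Its degree is its signed area divided by the area of $T$. The term $\beta$ vanishes on the boundary and can be dropped. Then the square in $P_{ab}$ maps to the parallelogram spanned by $a-\gamma$ and $(b-\gamma)\phi$. By bilinearity,
\[
\sum_{a,b\in\{0,1\}}(-1)^{a+b}\det\bigl(a-\gamma,\,(b-\gamma)\phi\bigr)=\det(1,\phi).
\]
There are two squares in $P$, and they have the same orientation. So the class is $\pm2[T]$, with a sign that does not depend on $\gamma$. The fiber $T$ meets the zero orbit once.
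\end{proof}

\begin{proof}[Proof of Proposition~\ref{even}]
By Lemma~\ref{count} we have $z\cdot Z=\pm6$, so $z\cdot Z\ne0$ on some component of $B_0$. Let $B$ be the cover of that component corresponding to its mod $2$ homology. Every component of a connector has positive genus, so every component of its preimage covers it with even degree. Over such a component of type $a$, the total intersection number of $z$ with $p_a$ is therefore even. A homotopy inside $N_a$ brings all these intersections to a single point. The section is now even.
\end{proof}

\section{Application to the signature}\label{application}

\begin{proof}[Proof of Theorem~\ref{section}]
Take $B$ and $z$ as in Proposition~\ref{even}, and write $X$ for the torus bundle over $B$. By Proposition~\ref{closed} and Theorem~\ref{KLthm}, $X$ is purely pseudo-Anosov as a bundle of tori with three marked points. The surface $B$ has genus at least two, since it contains essential subsurfaces of negative Euler characteristic.

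Let $G$ be the quotient of $\pi_1(X\setminus Z)$ by the squares of all meridians of $Z$. It is an extension of $\pi_1(B)$ by the orbifold group
\[
G_0=\langle f_1,f_2,m_0,m_1,m_2\mid [f_1,f_2]m_0m_1m_2,\ m_0^2,\ m_1^2,\ m_2^2\rangle .
\]
Since $z$ is even, it splits this extension: $G=G_0\rtimes\pi_1(B)$.

Map $G_0$ onto $(\Z/2)^2$ by killing $f_1,f_2$ and sending $m_0,m_1,m_2$ to the three non-zero elements. The kernel $G_1$ is the fundamental group of a closed surface of Euler characteristic $4\cdot(-3/2)=-6$, that is, of $S_4$. After passing to a finite cover of $B$ we may assume that $\pi_1(B)$ normalizes $G_1$.

The subgroup $G_1\rtimes\pi_1(B)$ defines a fiberwise branched cover $\pi\colon Y\to X$ with fiber $S_4$. It has local degree $2$ at every point over $Z$. By construction $z$ lifts to $Y$ away from its finitely many intersections with $Z$, and the lift extends continuously over these points to a section $\tilde z$.

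By Lemma~\ref{covers}(iii), $Y$ is purely pseudo-Anosov. The vertical tangent bundle of $X$ is trivial, so $e(X)=0$, $\sigma(X)=0$ and $p_i\cdot p_i=0$. Lemma~\ref{covers}(ii) gives $\sigma(Y)=0$. If $R$ is the ramification locus, then $\pi^*[Z]=2[R]$, and \eqref{RH} gives $e(Y)=-[R]$. Hence
\[
\tilde z\cdot\tilde z=-\tilde z\cdot R=-\tfrac12\,z\cdot Z\ne0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $Y\to B$ and $\tilde z$ be as above. Regard $\tilde z$ as a marked point in the fibers. An essential simple closed curve in $S_4$ with one marked point is still essential in $S_4$. So $Y$ is also purely pseudo-Anosov as a bundle of once-marked surfaces.

Given $g\ge44$, put
\[
d=\Bigl\lceil\frac{2g-1}{7}\Bigr\rceil,\qquad m=7d-(2g-2).
\]
Then $d\ge13$ and $1\le m\le7$, and $m\le5$ if $d=13$. So $m\le d/2$, and we can write $d=n_1+\dots+n_m$ with all $n_j\ge2$. The number $d-m=2g-2-6d$ is even. Over a closed oriented surface of positive genus, this parity condition is sufficient for the existence of a connected cover with one branch point and local degrees $n_1,\dots,n_m$ \cite{EKS}. The resulting cover of $S_4$ has Euler characteristic $-6d-(d-m)=2-2g$.

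By Lemma~\ref{covers}, after passing to a finite cover of $B$, it extends to a purely pseudo-Anosov $S_g$-bundle $E$ branched along $\tilde z$, and
\[
\sigma(E)=-\frac{\tilde z\cdot\tilde z}{3}\sum_{j=1}^m\frac{n_j^2-1}{n_j}\ne0.\qedhere
\]
\end{proof}

\begin{remark}
The same proof works for some smaller values of $g$. The smallest is $g=11$, obtained from $d=3$ and $m=1$.
\end{remark}

\section{Questions}\label{questions}

Surface bundles over surfaces with fiber of genus at most two have signature zero. Our construction takes two branched covers in succession, and this is what forces the genus up.

\medskip\noindent\textbf{Question 1.} Is there a purely pseudo-Anosov $S_g$-bundle with non-zero signature for every $g\ge3$?

\medskip
The connectors have very large genus and contribute nothing to the intersection numbers in Lemma~\ref{count}. So the signature of our bundles is small compared with their Euler characteristic.

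\medskip\noindent\textbf{Question 2.} For fixed $g$, is the supremum of $|\sigma(E)|/\chi(E)$ over the atoroidal $S_g$-bundles equal to the supremum over all $S_g$-bundles whose base has genus at least two?

\medskip
A non-isotrivial holomorphic family of smooth curves over a closed curve has positive signature. Theorem~\ref{main} shows that the signature does not prevent such a family from being atoroidal.

\medskip\noindent\textbf{Question 3.} Is there an atoroidal Kodaira fibration?

\begin{thebibliography}{HRW}

\bibitem[A]{A} M. F. Atiyah, \emph{The signature of fibre-bundles}, in: Global Analysis (Papers in Honor of K. Kodaira), Univ. Tokyo Press (1969), 73--84.

\bibitem[BC]{BC} M. D. Baker, D. Cooper, \emph{Finite-volume hyperbolic 3-manifolds contain immersed quasi-Fuchsian surfaces}, Algebr. Geom. Topol. 15 (2015), 1199--1228.

\bibitem[EKS]{EKS} A. L. Edmonds, R. S. Kulkarni, R. E. Stong, \emph{Realizability of branched coverings of surfaces}, Trans. Amer. Math. Soc. 282 (1984), 773--790.

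\bibitem[EN]{EN} H. Endo, S. Nagami, \emph{Signature of relations in mapping class groups and non-holomorphic Lefschetz fibrations}, Trans. Amer. Math. Soc. 357 (2005), 3179--3199.

\bibitem[FM]{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press (2012).

\bibitem[G]{Gu} F. Gu\'eritaud, \emph{On canonical triangulations of once-punctured torus bundles and two-bridge link complements} (with an appendix by D. Futer), Geom. Topol. 10 (2006), 1239--1284.

\bibitem[HT]{HT} H. Hamidi-Tehrani, \emph{Groups generated by positive multi-twists and the fake lantern problem}, Algebr. Geom. Topol. 2 (2002), 1155--1178.

\bibitem[HRW]{HRW} X. H. Han, Z. Rao, J. Wan, \emph{Counting surface subgroups in cusped hyperbolic 3-manifolds}, arXiv:2602.20098.

\bibitem[Ha]{Har} J. Harer, \emph{The second homology group of the mapping class group of an orientable surface}, Invent. Math. 72 (1983), 221--239.

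\bibitem[Hi]{Hi} F. Hirzebruch, \emph{The signature of ramified coverings}, in: Global Analysis (Papers in Honor of K. Kodaira), Univ. Tokyo Press (1969), 253--265.

\bibitem[KL]{KL} A. E. Kent, C. J. Leininger, \emph{Atoroidal surface bundles}, arXiv:2405.12067.

\bibitem[K]{Ko} K. Kodaira, \emph{A certain type of irregular algebraic surfaces}, J. Analyse Math. 19 (1967), 207--215.

\bibitem[LMR]{LMR} J.-F. Lafont, N. Miller, L. Ruffoni, \emph{On signatures of the atoroidal bundles of Kent--Leininger}, preprint (2024).

\bibitem[MR]{MR} C. Maclachlan, A. W. Reid, \emph{The arithmetic of hyperbolic 3-manifolds}, Graduate Texts in Math. 219, Springer (2003).

\bibitem[MZ]{MZ} J. D. Masters, X. Zhang, \emph{Closed quasi-Fuchsian surfaces in hyperbolic knot complements}, Geom. Topol. 12 (2008), 2095--2171.

\bibitem[S]{Sc} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. (2) 17 (1978), 555--565.

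\bibitem[T]{T} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes (1979).

\end{thebibliography}

\end{document}
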